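\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\operatorname{Gal}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Global integrability from a single elliptic solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an algebraic Hamiltonian with two degrees of freedom which has an elliptic solution. We prove that if this one solution passes the Painlev\'e test, and if its Floquet multipliers satisfy a first order non-degeneracy condition, then $H$ has a second first integral, rational on the whole phase space. Outside an explicit torsion case, $H$ is even algebraically completely integrable and all its solutions are meromorphic. For an elliptic solution with a single principal pole, this gives a global converse of the Morales-Ramis-Sim\'o Theorem, in which only one variational equation, of known order, has to be tested. The non-degeneracy condition holds automatically for the Lyapunov orbits of a non-resonant equilibrium. No homogeneity and no Diophantine condition is assumed.
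\end{abstract}

\section{Integrability}

Let $M\subset\C^r$ be a smooth irreducible affine variety of dimension $4$, with an algebraic symplectic form $\omega$ and a regular function $H$. The Hamiltonian vector field $X=X_H$ is defined by $i_X\omega=dH$. A rational or algebraic Hamiltonian is brought to this form by taking a finite covering and removing a hypersurface. We call $H$ \emph{rationally integrable} if $X$ has a first integral $F\in\C(M)$ with $dH\wedge dF\neq0$.

For a non-constant solution with orbit $\Gamma$, we write $VE_k$ for the variational equation of order $k$. The main obstruction to integrability is the following.

\begin{thm*}[Morales-Ramis-Sim\'o \cite{MRS}]
If $X$ has a first integral meromorphic near $\Gamma$ and independent of $H$, then the Galois group of $VE_k$ over the meromorphic functions on $\Gamma$ is virtually Abelian for every $k$.
\end{thm*}

Ayoul and Zung \cite{AZ} extended this theorem to arbitrary vector fields, and Combot \cite{Combot} obtained a converse. He assumes that the monodromy is Diophantine, and either that it is non-resonant or that the Galois groups of the normal equations do not grow with $k$. A symplectic monodromy is always resonant. Moreover, the first integrals of \cite{Combot} are defined only near $\Gamma$, and in general not at the poles of the solution. We want a converse whose conclusion holds on all of $M$.

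We will obtain it by way of the older criterion of Kovalevskaya \cite{Kow}, which asks that the solutions have only poles. The sufficient forms of this criterion known to us, see \cite{AvM,ES}, bear on all the Laurent solutions of the system, or suppose that the first integrals have been found. Here we examine the poles of one solution only.

\begin{defi}
A solution $z(t)$, meromorphic on $\C$ and finite at $t=0$, \emph{passes the Painlev\'e test} if the local flow $\varphi(t,p)$ extends meromorphically to a neighbourhood of $\C\times\{z(0)\}$ in $\C\times M$.
\end{defi}

The condition is local at each pole. It holds when the Laurent series of $z$ belongs to a convergent family whose four parameters, including the position of the pole, are local coordinates on the space of solutions. For an elliptic solution there are finitely many poles to test, so the condition is open in families.

\begin{defi}
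A \emph{Floquet family} consists of non-constant solutions $z_h(t)$ of energy $h$, for $h$ in a disc, and of solutions $\xi_h(t)$ of their equations $VE_1$, such that
$$z_h(t+T_j(h))=z_h(t),\qquad \xi_h(t+T_j(h))=\lambda_j(h)\xi_h(t),\qquad j=1,2.$$
Here $z,\xi$ are meromorphic in $(t,h)$ and holomorphic at $t=0$, with $\xi_h(0)\ne0$. The functions $T_j,\lambda_j$ are holomorphic, and $\tau=T_2/T_1$ satisfies $\Im\tau>0$. The family is
\begin{itemize}
\item \emph{non-degenerate} if $\displaystyle\kappa=T_1\frac{d\log\lambda_2}{dh}-T_2\frac{d\log\lambda_1}{dh}$ is not identically zero;
\item \emph{torsion} if $T_1\log\lambda_2-T_2\log\lambda_1\in2\pi i(\Q T_1+\Q T_2)$ for all $h$.
\end{itemize}
\end{defi}

The usual example is an invariant plane whose normal variational equation is a Lam\'e equation of integer index. Our main result is the following.

\begin{thm}\label{thm1}
If one member of a non-degenerate Floquet family passes the Painlev\'e test, then $H$ is rationally integrable.
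\end{thm}

We say that $H$ is \emph{algebraically completely integrable} if it is rationally integrable and the components of a general fibre of $(H,F)$ are birational to semi-Abelian varieties on which $X_H$ and $X_F$ are translation invariant.

\begin{thm}\label{thm2}
Assume that $H$ has a Floquet family which is non-degenerate and not torsion. The following are equivalent.
\begin{enumerate}
\item One member of the family passes the Painlev\'e test.
\item $H$ is algebraically completely integrable.
\item The flow extends meromorphically to $\C\times M$.
\end{enumerate}
\end{thm}

To return to Galois groups, take $M=\C^4$ with coordinates $Z_i$. Let $t_0$ be a pole of $z(t)$ and put $s=t-t_0$. The pole is \emph{principal} if there are integers $w_i$ with the following two properties.
\begin{itemize}
\item The functions $s^{w_i}z_i(t)$ have limits $c_i$ at $s=0$, and some $w_ic_i$ is non-zero.
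\item In the variables $u_i=s^{w_i}(Z_i-z_i(t))$ the system reads $s\,du/ds=f(s,u)$, with $f$ holomorphic at $0$. The eigenvalues of $\partial_uf(0,0)$ are $-1$ and three positive integers $\rho_1\le\rho_2\le\rho_3$.
\end{itemize}
These eigenvalues are the Kovalevskaya exponents. The definition does not exclude logarithms in the nearby solutions.

\begin{thm}\label{thm3}
Let $M=\C^4$, and let $z$ be a member of a non-degenerate Floquet family whose multipliers $\lambda_1,\lambda_2$ are not both roots of unity. Assume that $z$ has a single pole modulo $\Z T_1+\Z T_2$, and that this pole is principal. The following are equivalent.
\begin{enumerate}
\item $\Gal(VE_k)$ is virtually Abelian for $k=\rho_3$.
\item $z$ passes the Painlev\'e test.
\item $H$ is rationally integrable.
\item $X$ has a first integral independent of $H$ and meromorphic near the orbit of $z$.
\end{enumerate}
\end{thm}

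Finally, consider an equilibrium of energy $0$ with non-zero eigenvalues $\pm\nu_1,\pm\nu_2$ such that $\nu_2/\nu_1\notin\Q$. Lyapunov's theorem \cite{SM} gives solutions of small energy $h\neq0$ with a complex period $T_1(h)$ and multipliers $\lambda_1(h)^{\pm1}$. These functions are holomorphic at $0$, with $T_1(0)=2\pi i/\nu_1$ and $\lambda_1(0)=e^{2\pi i\nu_2/\nu_1}$. We restrict $h$ to a disc centred at $0$ on which $\lambda_1\ne\pm1$, and call these solutions Lyapunov orbits. For them, no condition on $\kappa$ is needed.

\begin{thm}\label{thm4}
If one Lyapunov orbit of such an equilibrium is an elliptic solution which passes the Painlev\'e test, then $H$ is rationally integrable.
\end{thm}

The ellipticity of the solution matters. The second Painlev\'e equation, written as an autonomous system with two degrees of freedom, has only meromorphic solutions, and yet for suitable parameters it is proved to be non-integrable \cite{Mor}. Global conclusions from one compact leaf were known for foliations of codimension one \cite{CLPT}. They rely on Ueda's theory of hypersurfaces, whereas our leaf has codimension two in its energy level.

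The idea of the proof is as follows. A theorem of Moser fills a neighbourhood of the solution with invariant analytic surfaces. Infinitely many of them are unions of compact elliptic curves, which in general are not orbits. That such curves appear at resonances goes back to Arnold \cite{Arn}, and we locate them by means of Betti coordinates, as is done for torsion values in \cite{CDMZ}. We show that these surfaces are algebraic, and the Darboux-Jouanolou Theorem then gives the first integral. The article is organised in this way.
\begin{itemize}
\item In section 2, we normalise the system near the solution, poles included.
\item In section 3, we construct the algebraic surfaces and prove Theorem \ref{thm1}.
\item In section 4, we complete the invariant surfaces into groups and prove Theorem \ref{thm2}.
\item In section 5, we prove Theorems \ref{thm3} and \ref{thm4} and treat an example.
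\end{itemize}

\section{The Ziglin group of an elliptic solution}

\subsection{Generators}

Let $z(t)$ be a solution of energy $h_0$, with independent periods $T_1,T_2$, which passes the Painlev\'e test. Near $z(0)$ we choose coordinates $(t,h,x,y)$ such that
$$z(0)=(0,h_0,0,0),\qquad H=h,\qquad \omega=dt\wedge dh+dx\wedge dy,\qquad X=\partial_t.$$
By the flow, the inverse of this chart extends to a map $\Phi$ with values in $M$, meromorphic near the line $\C\times\{(h_0,0,0)\}$. At the points of this line which are not poles of $z$, it is a local symplectic isomorphism.

Since $z(T_j)=z(0)$, there is a unique germ $\gamma_j$ sending $(0,h_0,0,0)$ to $(T_j,h_0,0,0)$ with $\Phi\circ\gamma_j=\Phi$. It preserves $\omega$, $h$ and $\partial_t$. It therefore has the form
$$\gamma_j(t,h,x,y)=(t+\theta_j(h,x,y),\;h,\;g_j(h,x,y)),$$
and is defined for all $t$. By uniqueness, $\gamma_1$ and $\gamma_2$ commute. The area preserving maps $g_1,g_2$ generate the holonomy group, called the Ziglin group in \cite{Combot}.

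\subsection{Normal form}

The next lemma is Moser's theorem \cite{Moser}. We include a proof because we need complex coefficients and a parameter. We put $I=xy$, give the weight $i-j$ to $x^iy^j$, and write $f_k$ for the part of weight $k$ of a series $f$.

\begin{lem}\label{moser}
Let $g=(\lambda x+f,\lambda^{-1}y+\tilde f)$ be an area preserving germ depending holomorphically on $h$, with $f,\tilde f$ of order at least $2$ and $|\lambda|\ne1$. An area preserving change of $(x,y)$, holomorphic in $h$, transforms $g$ into $R=(ux,u^{-1}y)$ with $u=u(h,I)$.
\end{lem}

\begin{proof}
We look for $\Psi=(x+\alpha,y+\beta)$, with $\alpha,\beta$ of order at least $2$ and $\alpha_1=\beta_{-1}=0$, such that $\Psi\circ R=g\circ\Psi$. Leaving aside the part of weight $-1$ of the second component, this equation reads
$$u=\lambda+\frac{(f\circ\Psi)_1}{x},\qquad \alpha_k=\frac{(f\circ\Psi)_k}{u^k-\lambda}\ \ (k\neq1),\qquad \beta_k=\frac{(\tilde f\circ\Psi)_k}{u^k-\lambda^{-1}}\ \ (k\ne-1).$$
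Take $h$ in a small disc and use the algebra norm $\|\sum c_{ij}x^iy^j\|=\sum\sup_h|c_{ij}|\,\epsilon^{i+j}$. As $|\lambda|\ne1$, the inverses of the denominators are bounded and Lipschitz in $u$ on a small ball $\|u-\lambda\|\le\delta$, uniformly in $k$ and $\epsilon$. In the variables $(u-\lambda,\alpha/\epsilon,\beta/\epsilon)$, the right hand sides have size and Lipschitz constant $O(\epsilon)$. So there is a convergent solution.

For this solution, $g\circ\Psi=\Psi\circ R+(0,y\,e(h,I))$ with $e(h,0)=0$. Suppose that $e$ has a lowest term $e_mI^m$, and let $J$ be the Jacobian of $\Psi$. Taking Jacobians gives
$$J-J\circ R=(m+1)\lambda e_mI^m+\text{terms of degree}>2m.$$
The left side has no part of weight $0$, a contradiction. Thus $e=0$ and $J=J\circ R$, so $J$ is a function of $(h,I)$. The further change $x\mapsto x\,k(h,I)$ with $\partial_I(Ik)=J$ restores the area form and preserves the shape of $R$.
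\end{proof}

From now until the end of section 4, we assume the hypothesis of Theorem \ref{thm1}. As $\kappa\not\equiv0$, one of the $\lambda_j$ is non-constant. Replacing $(T_1,T_2)$ by $(T_2,-T_1)$ if necessary, and moving $h_0$ slightly, we may assume that $z_{h_0}$ passes the test and that
$$|\lambda_1(h_0)|\neq1,\qquad\kappa(h_0)\neq0.$$

\begin{prop}\label{normal}
The coordinates can be chosen so that
$$\gamma_j(t,h,x,y)=(t+T_j(c),\;h,\;e^{a_j(c)}x,\;e^{-a_j(c)}y),\qquad c=(h,I),$$
where $T_j,a_j$ are holomorphic, $T_j(h,0)=T_j(h)$ and $e^{a_j(h,0)}=\lambda_j(h)$. The function $\tau(c)=T_2(c)/T_1(c)$ satisfies
\begin{equation}\label{twist}
\partial_I\tau(h,0)=\kappa(h)/T_1(h)^2.
\end{equation}
\end{prop}

\begin{proof}
The solutions $z_h$ give fixed points of $g_1$ with eigenvalues $\lambda_1^{\pm1}$. We move them to $x=y=0$, diagonalise so that $\xi_h$ corresponds to $\partial_y$, and apply Lemma \ref{moser}. An area preserving change depending on $h$ modifies $\omega$ by a term $dW\wedge dh$, which is removed by translating $t$ by the function $W(h,x,y)$.

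Write $g_2=(P,Q)$. As $g_2$ commutes with $g_1$, the product $PQ$ is invariant under $g_1$, so it has weight $0$. The relation $P\circ g_1=e^{a_1(h,PQ)}P$ then forces $P$ to have weight $1$. Likewise $Q$ has weight $-1$, and preservation of area gives $PQ=I$.

Finally, $\gamma_j$ is symplectic, which means $d\theta_j\wedge dh+da_j\wedge dI=0$. So $\theta_j$ is a function $T_j(h,I)$, and $\partial_IT_j=\partial_ha_j$. This gives \eqref{twist}.
\end{proof}

We let $c$ vary in a small bidisc $S$ centred at $(h_0,0)$. By \eqref{twist}, we may assume that $\partial_I\tau\ne0$ on $S$ and that $I\mapsto\tau(h,I)$ is injective for each $h$.

\subsection{Betti coordinates}

Since $T_1,T_2$ are independent over $\R$, there are unique real analytic functions $\mu:S\to\C$ and $b=(b_1,b_2):S\to\R^2$ such that
\begin{equation}\label{betti}
a_j=\mu T_j+2\pi i\,b_j,\qquad j=1,2.
\end{equation}
The open set
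$$|h-h_0|<\epsilon,\qquad|xe^{-\mu t}|<\epsilon,\qquad|ye^{\mu t}|<\epsilon$$
is invariant under $\gamma_1,\gamma_2$, which generate a free and proper action of $\Z^2$. Let $U$ be the quotient. Every point of $U$ has a representative with $t$ in a period parallelogram and $x,y=O(\epsilon)$. So for small $\epsilon$, the map $\Phi$ induces a meromorphic map from $U$ to $M$.

We write $U_h$ for an energy level of $U$. It contains the compact curve $\bar\Gamma_h=\{x=y=0\}$. For $c=(h,I)$ with $I\neq0$, let $L_c$ be the connected invariant surface $\{xy=I\}$ of $U_h$.

Suppose that $b(c)\in\Q^2$, with denominator $q$. By \eqref{betti}, for $|I|/\epsilon<|x|<\epsilon$ the formula
\begin{equation}\label{curves}
\iota_x(t)=(t,\;h,\;xe^{\mu t},\;Ix^{-1}e^{-\mu t})
\end{equation}
defines a holomorphic map from the elliptic curve $E=\C/(q\Z T_1(c)+q\Z T_2(c))$ to $L_c$. The images of these maps foliate $L_c$.

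\section{Algebraic results}

\subsection{Rational values of the Betti coordinates}

\begin{lem}\label{algfam}
Consider a Floquet family with $\lambda_1\neq\pm1$. Let $\xi^1$ be a non-zero component of $\xi$, and put $\ell=\dot\xi^1/\xi^1$ and $v=\xi/\xi^1$. Over a smaller disc, the curves $\C/(\Z T_1+\Z T_2)$, with their form $dt$ and their rational functions $z,v,\ell$, are part of an algebraic family over an algebraic curve $\mathcal B$.
\end{lem}

\begin{proof}
We choose the origin of time so that one coordinate of $z_h(0)$ is a constant and has non-zero time derivative. On a smaller disc, the degrees of $z,v,\ell$ are constant, and so are the residues of $\ell$, which are integers.

Consider all Weierstrass cubics endowed with rational functions $z,v,\ell$ of these degrees, such that $\ell$ has simple poles with these residues, $(z,v)$ has values in $TM$, $z(0)$ is normalised as above, and
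$$\dot z=X(z),\qquad\dot v+\ell v=\nabla X(z)v,\qquad v^1=1.$$
They form an algebraic variety. A point of this variety close to our family gives a solution with a period close to $T_1$. As $\lambda_1\neq1$, the return map for this period has only one nearby fixed point on each energy level. So the solution is some $z_h$, and the periods of the cubic are the $T_j(h)$. The solution $v\exp\int\ell\,dt$ of $VE_1$ has a multiplier close to $\lambda_1$, which is a simple eigenvalue of the monodromy along $T_1$. So it is proportional to $\xi_h$. The variety therefore coincides locally with our one-parameter family.
\end{proof}

We will use Manin's theorem \cite{Manin} in the following form, see also \cite{UU}. Consider a section of a non-isotrivial elliptic scheme over a complex algebraic curve. If its elliptic logarithm is locally a combination of the periods with constant real coefficients, then the section is torsion.

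\begin{prop}\label{dense}
If $b$ is constant on $S$, it is rational. In all cases, there is a non-empty open set of energies $h$ such that $b(h,I)\in\Q^2$ for a sequence of non-zero $I$ tending to $0$.
\end{prop}

\begin{proof}
Put $\zeta=(a_2-\tau a_1)/2\pi i$. This function is holomorphic, and $\zeta=b_2-\tau b_1$.

Suppose first that $b$ is constant. Then \eqref{betti} gives $\kappa=\mu T_1^2\,\partial_h\tau$ on $I=0$, so the elliptic scheme of Lemma \ref{algfam} is not isotrivial. It has the section $\sum_p\operatorname{res}_p(\ell\,dt)\cdot p$. Integrating $t\,\ell(t)\,dt$ around a period parallelogram shows that the logarithm of this section is $\pm T_1\zeta=\pm(b_2T_1-b_1T_2)$ modulo periods. By Manin's theorem $b$ is rational, and both statements follow.

Suppose now that $b$ is not constant. On an energy level we have
$$db_2-\tau\,db_1=(\partial_I\zeta+b_1\partial_I\tau)\,dI.$$
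If the factor in parentheses vanished on all of $S$, the real functions $b_1=-\partial_I\zeta/\partial_I\tau$ and $b_2=\zeta+\tau b_1$ would be holomorphic, hence constant. So for an open set of $h$, this real analytic factor is non-zero for a dense set of $I$. As $\tau$ is not real, the map $I\mapsto b(h,I)$ is a local diffeomorphism at these points. It thus takes rational values on a dense set.
\end{proof}

\subsection{Algebraic invariant surfaces}

We fix $h$ close to $h_0$. Let $M_h$ be the irreducible component of $\{H=h\}$ through $z_h(0)$, and let $K=\C(M_h)$. Through $\Phi$, we regard $K$ as a field of meromorphic functions on $U_h$. It is stable under $X=\partial_t$.

Let $\Sigma$ be the set of points of $U_h$ at which no three elements of $K$ form a holomorphic coordinate system. It is an intersection of analytic sets, so it is analytic. It does not contain $\bar\Gamma_h$, because $\Phi$ is a local isomorphism above $z_h(0)$.

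\begin{lem}\label{coord}
After decreasing $\epsilon$, the set $\Sigma$ is contained in finitely many irreducible analytic sets of dimension at most $1$.
\end{lem}

\begin{proof}
As $\bar\Gamma_h$ is compact, it is enough to show that no component $D$ of $\Sigma$ of dimension $2$ meets it. Such a $D$ cannot be invariant under $X$, since it would then contain $\bar\Gamma_h$. So near a general point of $D$ there are coordinates $(s,x,y)$ with $D=\{s=0\}$ and $X=\partial_s$.

Let $\mathcal O\subset K$ be the ring of functions without a pole along $D$. It is stable under $X$, and its fraction field is $K$. Since $D\subset\Sigma$, the differentials of its elements have rank less than $3$ along $D$. Hence there is a non-zero vector field $Y$, with coefficients depending on $(x,y)$ only, such that $Yf$ vanishes on $D$ for all $f\in\mathcal O$. Then $X^j(Yf)=Y(X^jf)$ vanishes on $D$ for all $j$, so $Yf=0$. Thus $Y$ annihilates $K$. This is impossible, as $\Phi$ has generic rank $3$ on $U_h$.
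\end{proof}

\begin{prop}\label{algsurf}
For all but finitely many small $I\ne0$ with $b(h,I)\in\Q^2$, some non-zero element of $K$ vanishes on $L_{(h,I)}$.
\end{prop}

\begin{proof}
Put $c=(h,I)$. By Lemma \ref{coord}, after excluding finitely many $I$, the set $L_c\cap\Sigma$ is countable. Suppose that no non-zero element of $K$ vanishes on $L_c$. Then every element of $K$ restricts to a meromorphic function on $L_c$. We will take the Zariski closure of the family of curves \eqref{curves}, and show that its nearby members still lie in $L_c$.

Choose $x_0$ such that $\iota_{x_0}(E)$ avoids $\Sigma$. Cover $E$ by finitely many small discs $E_k$ with connected pairwise intersections, such that $\iota_{x_0}(\bar E_k)$ lies in a chart with coordinates $u^k\in K^3$. Let $f=(f_1,\dots,f_m)$ be the list of all these coordinates, and let $N\subset\C^m$ be the Zariski closure of the image of $f$. It is irreducible of dimension $3$. Let $N^\circ\subset N$ be the dense open set where $N$ is smooth and all the projections $u^k$ are \'etale.

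Call a point of our charts \emph{good} if $f$ is holomorphic there, with value in $N^\circ$. At a good point, $f$ is a local isomorphism onto $N$. By our assumption, a general point of $L_c$ in these charts is good.

Moving $x_0$ slightly, we may assume that $\psi_x=f\circ\iota_x$ is, for $x$ near $x_0$, a holomorphic family of $m$-tuples of rational functions on $E$ with constant degrees. The tuples with these degrees form an algebraic variety. Let $\mathcal Z$ be the Zariski closure of the $\psi_x$ in it. It is irreducible, and its elements map $E$, minus the poles, into $N$. We choose $x$ such that $\psi_x$ is a smooth point of $\mathcal Z$ and a general point of $\iota_x(E)$ is good.

Let $\psi\in\mathcal Z$ be close to $\psi_x$. On $E_k$ we define a map $\tilde\psi_k$ to $U_h$, close to $\iota_x$, by applying the inverse of the chart $u^k$ to the corresponding three components of $\psi$. Every non-empty $E_k\cap E_l$ contains a point $e$ with $\iota_x(e)$ good. Near $e$, both $\tilde\psi_k$ and $\tilde\psi_l$ equal $f^{-1}\circ\psi$. So these maps glue to a holomorphic map $\tilde\psi:E\to U_h$ with $f\circ\tilde\psi=\psi$.

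As $E$ is compact, the function $xy$ takes a constant value $I'$ on $\tilde\psi(E)$. Lift $\tilde\psi$ to $\C$, and let $\tilde t$ be its first coordinate. Since $\tilde\psi$ is close to $\iota_x$, we have
$$\tilde t(t+qT_j(h,I))=\tilde t(t)+qT_j(h,I'),\qquad j=1,2.$$
The derivative of $\tilde t$ is entire and doubly periodic, so $\tilde t$ is affine. Hence $\tau(h,I')=\tau(h,I)$, and injectivity gives $I'=I$. So $\tilde\psi(E)\subset L_c$.

The rational evaluation map $\mathcal Z\times E\dashrightarrow N$ thus has rank at most $2$ on an open set, and its image lies in a proper algebraic subset of $N$. But this image contains the image under $f$ of an open part of $L_c$. This contradicts our assumption.
\end{proof}

\subsection{End of proof of Theorem \ref{thm1}}

The Darboux-Jouanolou Theorem states that a rational vector field on an irreducible complex variety, with infinitely many invariant irreducible hypersurfaces, has a non-constant rational first integral. See \cite{Jou}, and \cite{BLLM} for this form.

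\begin{proof}
Take $h$ in the open set of Proposition \ref{dense}. By Proposition \ref{algsurf}, infinitely many of the local surfaces $\{xy=I\}$ near $z_h(0)$ lie in irreducible algebraic surfaces of $M_h$. These are invariant under $X$. The local surfaces accumulate on $\{xy=0\}$, so one algebraic surface contains only finitely many of them. Hence $X$ has a non-constant rational first integral on $M_h$.

Let $k$ be a countable algebraically closed field over which $M,\omega,H$ are defined. We may take $h$ transcendental over $k$. Then $M_h$ comes from a component of the geometric generic fibre of $H$ by extension of constants. The existence of a non-constant first integral of given degree is a constructible condition, so there is one defined over $\overline{k(H)}$. It is algebraic over $k(M)$ and transcendental over $k(H)$. The coefficients of its minimal polynomial over $k(M)$ are first integrals, and one of them is transcendental over $k(H)$. This coefficient is the required $F$.
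\end{proof}

\section{Completion of the invariant surfaces}

In this section the family is also assumed not to be torsion. By Proposition \ref{dense}, $b$ is then non-constant. It follows from \eqref{betti} that \emph{$\mu$ is not holomorphic on any open subset of $S$}. We will use this fact twice.

\subsection{Meromorphic extension}

For $I\ne0$ put $w=\log x$, so that $\omega=dt\wedge dh+dw\wedge dI$. The surface $L_c$ is an open subset of the group
$$G_c=\C^2/\Lambda_c,\qquad\Lambda_c=\Z(T_1,a_1)+\Z(T_2,a_2)+\Z(0,2\pi i).$$
The real linear form $\sigma=\Re(w-\mu(c)t)$ has kernel $\R\Lambda_c$. It defines a proper function on $G_c$, and $L_c$ is given by $\log(|I|/\epsilon)<\sigma<\log\epsilon$.

We use Levi's extension theorem \cite{Siu}. Suppose that a domain has a smooth boundary near a point, and that the Levi form has a negative eigenvalue there. Then every meromorphic function on the domain extends across this point.

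\begin{prop}\label{levi}
Over a suitable ball $S'\subset S$, the map $\Phi$ extends meromorphically to the whole family of groups $G_c$.
\end{prop}

\begin{proof}
Take a small ball on which $I\ne0$ and $\bar\partial\mu\ne0$. Take $\sigma_0,\delta$ such that, over this ball, $\Phi$ is defined for $|\sigma-\sigma_0|<2\delta$. Let $\chi\geq0$ be smooth with compact support in the ball, and equal to $1$ on a smaller ball $S'$. For $s\geq0$, set
$$\Omega_s=\{|\sigma-\sigma_0|<\delta+s\chi(c)\}.$$

Each side of the boundary is a level set of a function $\varrho=\sigma\pm s\chi(c)$, and $\partial_t\varrho=-\mu/2$, $\partial_w\varrho=1/2$. The complex tangent space contains $v=\partial_t+\mu\partial_w$. For each coordinate $c_k$ of $c$, it also contains a vector $e_k=\partial_{c_k}+\beta_k\partial_w$. The Levi form satisfies
$$\mathcal L(v,\bar v)=0,\qquad\mathcal L(v,\bar e_k)=-\tfrac12\,\partial\mu/\partial\bar c_k.$$
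So $v$ is isotropic and not in the kernel, and the Levi form has eigenvalues of both signs.

Suppose that $\Phi$ extends to $\Omega_s$. By Levi's theorem it extends across the part of the boundary lying over the support of $\chi$. This part is compact, so $\Phi$ extends to $\Omega_{s'}$ for some $s'>s$. The set of admissible $s$ is also closed, so it is $[0,\infty)$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm2}}

\begin{proof}
The implication $3\Rightarrow1$ is clear. We begin with $1\Rightarrow2$.

\emph{The Abel map.} Let $F$ be given by Theorem \ref{thm1}. On a general level, $F\circ\Phi$ is a meromorphic germ in $(x,y)$ invariant under $g_1$. Since $|\lambda_1|\ne1$, the axes are the only irreducible germs of curves invariant under an iterate of $g_1$. So this germ is a monomial times a unit, and invariance forces it to have weight $0$. Hence $F\circ\Phi$ is a function $F(c)$, and $X_F=\partial_hF\,\partial_t+\partial_IF\,\partial_w$.

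We shrink $S'$ so that $(H,F)$ are coordinates on it, and so that the components of the fibres containing the $\Phi(L_c)$ have smooth projective models $V_c$ forming a smooth family. Proposition \ref{levi} gives meromorphic maps $\Phi_c:\C^2\dashrightarrow V_c$. The forms dual to the commuting fields $X_H,X_F$ are closed and rational on $V_c$. Constant combinations of them give a pair $\eta=(\eta_1,\eta_2)$, holomorphic in $c$, with $\Phi_c^*\eta=(dt,dw)$. Let $V_c^\circ$ be the Zariski open set where $\eta_1,\eta_2$ are regular and independent.

The group $\Pi_c\supset\Lambda_c$ of all periods of $\Phi_c$ is discrete. A local inverse of $\Phi_c$ is a primitive of $\eta$. It continues along all paths in $V_c^\circ$ and remains a right inverse of $\Phi_c$, so its determinations differ by elements of $\Pi_c$. We obtain an injective holomorphic map
$$A:V_c^\circ\to G'=\C^2/\Pi_c.$$
If $\eta$ has no poles, then $A$ extends to $V_c$. In this case $G'$ is compact, $A$ is bimeromorphic, and $G'$ is an Abelian surface. Otherwise, shrinking $S'$, we may assume that $\eta$ has poles for all $c$.

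\emph{The poles are logarithmic.} Let $C\subset V_c$ be a general hyperplane section, varying holomorphically with $c$. Let $p$ be a pole of $\eta|_C$, with local parameter $s$. We claim that $A(s)$ leaves every compact subset of $G'$ as $s\to0$. If not, a sequence $A(s_n)$ with $s_n\to0$ converges along one local branch of the analytic curve $\Phi_c^*C\subset G'$. Then $\Phi_c$ maps the normalisation of this branch onto a neighbourhood of $p$ in $C$, and pulls $\eta$ back to holomorphic forms. So $p$ would not be a pole.

In particular $G'$ is not compact. So $\Lambda_c$ has finite index in $\Pi_c$, and $\sigma$ is a proper function on $G'$. The harmonic function $\sigma(A(s))$ tends to $+\infty$ or to $-\infty$. By B\^ocher's theorem it is a non-zero multiple of $\log|s|$ plus a function harmonic at $0$. Thus $\eta_2-\mu(c)\eta_1$ has a simple pole at $p$.

The Laurent coefficients of $\eta_1,\eta_2$ at $p$ are holomorphic in $c$, while $\mu$ is not. Therefore $\eta_1$ and $\eta_2$ both have at most simple poles at $p$. Since $\eta$ is closed and $C$ is general, $\eta$ has logarithmic poles at the general points of its polar divisor.

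\emph{The residues are proportional.} With $s=e^{2\pi iu}$, a lift of $A$ near $p$ has the form
$$A_p(u)=u\varpi_p+\text{const}+O(e^{-2\pi\Im u}),\qquad\varpi_p\in\Pi_c,\quad\sigma(i\varpi_p)\ne0.$$
Let $p,p'$ be two poles such that $\sigma(i\varpi_p)$ and $\sigma(i\varpi_{p'})$ have the same sign. Suppose that $\varpi_p,\varpi_{p'}$ are independent over $\R$. They are then independent over $\C$, because otherwise $\C\varpi_p$ would lie in $\ker\sigma$.

Choose $\varpi\in\Pi_c$ outside their real span, and write $\varpi=\alpha\varpi_p-\beta\varpi_{p'}$. The equation $\sigma(\varpi)=0$ shows that $\Im\alpha$ and $\Im\beta$ are non-zero and have the same sign. Changing $\varpi$ into $-\varpi$, we may take them positive. For large $n$, the contraction principle solves $A_p(u)-A_{p'}(u')=n\varpi$ with $(u,u')=(n\alpha,n\beta)+O(1)$. This contradicts the injectivity of $A$.

So the $\varpi_p$ of a given sign are positive multiples of each other. The residue theorem gives $\sum_p\varpi_p=0$. Hence all the $\varpi_p$ are multiples of a single primitive element $\varpi_0$ of $\Pi_c$.

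\emph{The group structure.} Since $\sigma(i\varpi_0)\neq0$, the group $G'$ is an extension of an elliptic curve by $\C\varpi_0/\Z\varpi_0\simeq\C^*$. It is therefore a semi-Abelian variety, compactified by a $\mathbb P^1$-bundle. At a general point of the polar divisor, the projection of $A$ to the elliptic curve is holomorphic, and its fibre coordinate has a zero or a pole of finite order. So $A$ is meromorphic on $V_c$. Being injective on $V_c^\circ$, it is birational.

In both cases $X_H$ and $X_F$ become translation invariant. We may choose $c$ so that the values of $H,F$ are algebraically independent over a countable field of definition. The result then holds for the geometric generic fibre, whose components are conjugate, and thus for a general fibre.

It remains to prove $2\Rightarrow3$. Over a finite covering of a Zariski open subset of the $(H,F)$-plane, $M$ is birational to a group scheme on which the flow is holomorphic for all $t$. So the flow is meromorphic on $\C\times M'$ for a dense Zariski open set $M'\subset M$. It is single-valued there because this is true for small $t$. It is also holomorphic near $\{0\}\times M$. By the Hartogs-Levi theorem \cite{Siu}, a meromorphic function which extends across one point of an irreducible hypersurface extends across all of it, and sets of codimension two are removable. So the flow is meromorphic on $\C\times M$.
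\end{proof}

\section{Galoisian conditions and equilibrium points}

\subsection{Proof of Theorem \ref{thm3}}

\begin{proof}
The pole is principal, so the $VE_k$ are Fuchsian. Their Galois groups are therefore the Zariski closures of their monodromy groups, over the elliptic functions as well as over the meromorphic functions on the orbit. The implication $2\Rightarrow3$ is Theorem \ref{thm1}, $3\Rightarrow4$ is clear, and $4\Rightarrow1$ is the Morales-Ramis-Sim\'o Theorem. We prove $1\Rightarrow2$.

The solutions $\dot z$ and $\partial_hz$ of $VE_1$ span a symplectic plane on which the monodromy is unipotent. Its symplectic complement contains $\xi$. So $\Gal(VE_1)$ is triangular with diagonal $(1,1,\lambda,\lambda^{-1})$. Here $\lambda$ runs over all of $\C^*$, since the $\lambda_j$ are not both roots of unity. The kernel of $\Gal(VE_k)\to\Gal(VE_1)$ is unipotent, so $\Gal(VE_k)$ is connected. For $k=\rho_3$ it is therefore Abelian.

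The orbit is a torus with one puncture, so the loop around the pole is a commutator. Hence the flow along this loop agrees with the identity up to order $\rho_3$.

The vector field $s\partial_s+f(s,u)\partial_u$ has a holomorphic unstable manifold with eigenvalues $1,\rho_1,\rho_2,\rho_3$, which contains $\{u=0\}$. By the Poincar\'e-Dulac theorem, this manifold has coordinates $(s,v_1,v_2,v_3)$, with $v=0$ on $\{u=0\}$, in which $s\,dv_i/ds-\rho_iv_i$ contains only monomials $s^mv^n$ with $m+n\cdot\rho=\rho_i$. Putting $v_i=s^{\rho_i}e_i$, we obtain
$$s\,de/ds=Y(e),$$
where $Y$ is a triangular nilpotent polynomial vector field. The monodromy $\exp(2\pi iY)$ is a polynomial map of degree at most $\rho_3$, so it is the identity. As $\exp(tY)$ is polynomial in $t$, this implies $Y=0$.

We thus have a convergent family of Laurent solutions with parameters $e_1,e_2,e_3$. The variation $(s^{w_i}\dot z_i)_i$ given by a time translation is unbounded, so it is transverse to this family. The $e_i$ and the position of the pole are therefore coordinates on the space of solutions, and $z$ passes the test.
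\end{proof}

\noindent\textbf{Example}\\
Consider the H\'enon-Heiles type Hamiltonians
$$H=\tfrac12(p_1^2+p_2^2)-2q_1^3-q_1q_2^2-\tfrac13Cq_2^3+\tfrac12g_2q_1-\tfrac12Bq_2^2,\qquad(g_2,B)\ne(0,0).$$
The plane $q_2=p_2=0$ carries the solutions $q_1=\wp(t;g_2,g_3)$ with $g_3=-2h$. The normal equation is $\ddot\xi=(2\wp+B)\xi$. Hermite's solution gives a Floquet family. Differentiating its multipliers, one finds that $\kappa$ is a non-zero constant times
$$\frac{g_2^2-6g_2B^2+9Bg_3}{(g_2^3-27g_3^2)\sqrt{4B^3-g_2B-g_3}}.$$
So the family is non-degenerate. The pole is principal, with exponents $-1,1,4,6$. The nearby solutions begin with
\begin{align*}
q_1&=s^{-2}-\tfrac1{12}\alpha^2+\tfrac1{12}C\alpha^3s+\cdots,\\
q_2&=\alpha s^{-1}-\tfrac12C\alpha^2+\left(\tfrac1{12}\alpha^3+\tfrac12C^2\alpha^3-\tfrac12B\alpha\right)s+\cdots
\end{align*}
There is no logarithm at the exponent $4$ if and only if
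$$\tfrac5{12}C(1+3C^2)\alpha^4-\tfrac32BC\alpha^2=0.$$
There is then none at the exponent $6$, because a term $e\,s^4\log s$ in $q_1$ would contribute $-14e\log s$ to $H$. By Theorem \ref{thm3}, $H$ is rationally integrable if and only if $C=0$, or $B=0$ and $3C^2=-1$. The corresponding cubic parts are known integrable cases \cite{Hiet}, the second with an integral of degree $4$ in the momenta. Here the integrability follows from three terms of a Laurent series, with no search for the first integral.

\subsection{Proof of Theorem \ref{thm4}}

\begin{proof}
Let $T_2$ be a second period of the given orbit, with $\Im(T_2/T_1)>0$, and define $\gamma_1,\gamma_2$ as in section 2.1. The map $g_2$ commutes with $g_1$. It therefore preserves the unique fixed point of $g_1$ on each nearby level, and the eigenlines at this point. So the nearby Lyapunov orbits form a Floquet family. By Theorem \ref{thm1}, it is enough to prove that $\kappa\not\equiv0$.

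By Lemma \ref{algfam}, the family continues along any path in the $h$-plane which avoids a finite set. We continue it towards $h=0$ inside the Lyapunov disc. By analytic continuation it remains the Lyapunov family, with the same $T_1$ and $\lambda_1$. We reach a point of the smooth completion of $\mathcal B$, with local parameter $s$.

Put $a_j=\log\lambda_j$. The functions $T_1,a_1$ are holomorphic at $s=0$. So one turn around $s=0$ acts by
$$T_2\mapsto T_2+nT_1,\qquad a_2\mapsto a_2+na_1+2\pi im,\qquad n,m\in\Z.$$
We may therefore write
$$\tau=\frac{n\log s}{2\pi i}+\tilde\tau,\qquad a_2=(na_1+2\pi im)\frac{\log s}{2\pi i}+\tilde a,$$
where $\tilde\tau$ and $\tilde a$ are single-valued. Since $e^{2\pi i\tau}$ is bounded, $\tilde\tau$ is holomorphic at $0$.

If $n$ were $0$, the period parallelograms would remain bounded as $h\to0$. A solution starting close enough to the equilibrium has no pole in a given bounded set of times. So $z_h$ would be an elliptic solution without poles, hence constant. Thus $n\neq0$. Integrating around $s=0$, we find
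$$\oint\frac{\kappa}{T_1}\,dh=\oint(da_2-\tau\,da_1)=na_1(0)+2\pi im\in2\pi i\left(n\frac{\nu_2}{\nu_1}+\Z\right).$$
This is non-zero because $\nu_2/\nu_1\notin\Q$.
\end{proof}

\section{Conclusion}

With two degrees of freedom, conditions along one elliptic solution can decide the integrability of the whole system. The resonance of the symplectic monodromy, an obstacle in \cite{Combot}, is what provides the surfaces $L_c$. The poles are used as well: once they are filled in, infinitely many of these surfaces are unions of compact curves, and this forces them to be algebraic.

Three cases are not covered. The first is $\kappa\equiv0$, which includes the straight line solutions of homogeneous potentials. The second is that of curves of higher genus, where torsion becomes a condition of higher codimension. The third is that of three or more degrees of freedom. Some further hypothesis is needed there, as one sees by adding an uncoupled elliptic oscillator to a non-integrable system with an equilibrium. In addition, the compact curves no longer sweep out hypersurfaces in general, so the Darboux-Jouanolou Theorem would have to be replaced.

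\end{document}
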